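# An IP Szemerédi theorem for arbitrary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_1,\dots,T_d$ be commuting probability-preserving actions of an arbitrary group $G$, and let $\mu(A)\ge\delta>0$. We prove that the set of $g\in G$ with
$$\mu(A\cap T_1^gA\cap T_1^gT_2^gA\cap\dots\cap T_1^g\cdots T_d^gA)\ge c$$
is $\mathrm{IP}_r^*$, where $c>0$ and $r$ depend only on $d$ and $\delta$. In particular, this set is central\* and uniformly syndetic. This extends the Furstenberg–Katznelson IP Szemerédi theorem to all groups, and the non-commutative Roth theorem of Bergelson and McCutcheon to any number of actions. It answers questions of Austin and of Jamneshan and Pan.

## 1. Introduction

Let $T_1,\dots,T_d$ be measure-preserving actions of a group $G$ on a probability space $(X,\mu)$. They *commute* if $T_k^gT_l^h=T_l^hT_k^g$ for all $k\ne l$ and $g,h\in G$. For a measurable set $A$, put
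$$R_c(A)=\{g\in G:\ \mu(A\cap T_1^gA\cap T_1^gT_2^gA\cap\dots\cap T_1^g\cdots T_d^gA)\ge c\}.$$
This is the standard form of multiple recurrence for non-abelian groups, since recurrence for the unnested pattern $T_1^gA\cap T_2^gA$ can fail [BH, BL].

A set $R\subset G$ is *syndetic* if finitely many translates of it cover $G$. It is *central\** if it belongs to every minimal idempotent ultrafilter on $G$, and *IP\** if it belongs to every idempotent ultrafilter. It is $\mathrm{IP}_r^*$ if, for all $g_1,\dots,g_r\in G$, it contains a product $g_{n_1}\cdots g_{n_s}$ with $s\ge1$ and $n_1<\dots<n_s$. Each of these properties implies the one before it.

### Previous results

- For abelian groups, Furstenberg and Katznelson [FK1] proved the $\mathrm{IP}_r^*$ property of return times. Zorin-Kranich [Z] proved an IP theorem for nilpotent groups. McCutcheon [Mc] proved an IP double recurrence theorem under a partial commutativity hypothesis.
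- For countable amenable groups, syndeticity is due to Bergelson, McCutcheon and Zhang [BMZ] for $d=2$, and to Austin [A3] for all $d$. Jamneshan and Pan [JP] made the constants uniform over any uniformly amenable class, such as the solvable groups of a fixed derived length.
- For arbitrary countable groups, Bergelson and McCutcheon [BM] proved the central\* property when $d=2$. Bergelson, Robertson and Zorin-Kranich [BRZ] obtained strong lower bounds when $d=2$, the action is ergodic and the group is minimally almost periodic.

Austin [A3, §1] asked whether the theorem of [BM] extends to more actions. Jamneshan and Pan [JP, §1.2] record this as open. They also ask whether their constants can be made uniform over all amenable groups, and raise the possibility of uniformity over all groups.

### New results

**Theorem A.** *For every $d\ge1$ and $\delta>0$ there are $r\in\mathbb N$ and $c>0$ with the following property. Let $G$ be any group, let $T_1,\dots,T_d$ be commuting measure-preserving actions of $G$ on any probability space, and let $\mu(A)\ge\delta$. Then each of the sets $R=R_c(A)$ and $R=R_c(A)^{-1}$ satisfies:*

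1. *$R$ is $\mathrm{IP}_r^*$.*
2. *$R$ belongs to every idempotent ultrafilter on $G$.*
3. *$G$ is covered by $2^{r-1}$ left translates of $R$, and by $2^{r-1}$ right translates.*

This answers all the questions above. For $d\ge3$, even syndeticity is new for general groups. To our knowledge, the IP\* property for general groups is new already for $d=2$. The proof uses compactness and gives no explicit values of $r$ or $c$.

**Corollary.** *Let $G$ be a finite or amenable group, let $\mathfrak m$ be a left-invariant mean on $G^d$, and let $\mathfrak m(E)\ge\delta$. Then the set of $g\in G$ for which*
$$\mathfrak m\{x\in G^d:\ (gx_1,\dots,gx_k,x_{k+1},\dots,x_d)\in E\text{ for all }0\le k\le d\}\ge c$$
*has properties 1–3, with the same $r$ and $c$.*

This follows by viewing $\mathfrak m$ as an invariant measure on the Stone–Čech compactification of $G^d$.

We deduce Theorem A from a stronger statement, in which only about half of the commutation relations are assumed.

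**Theorem B.** *For every $d\ge1$ and $\delta>0$ there are $r\in\mathbb N$ and $c>0$ with the following property. Let $T_k(n)$, for $1\le k\le d$ and $1\le n\le r$, be invertible measure-preserving transformations of a probability space such that*
$$T_k(n)\,T_l(n')=T_l(n')\,T_k(n)\qquad\text{whenever }k>l\text{ and }n<n'.$$
*For $\alpha=\{n_1<\dots<n_s\}$ write $T_k(\alpha)=T_k(n_1)\cdots T_k(n_s)$. If $\mu(A)\ge\delta$, then some nonempty $\alpha\subset\{1,\dots,r\}$ satisfies*
$$\mu\big(A\cap T_1(\alpha)A\cap\dots\cap T_1(\alpha)\cdots T_d(\alpha)A\big)\ge c.$$

*Proof of Theorem A from Theorem B.* Taking $T_k(n)=T_k^{g_n}$ gives property 1 for $R_c(A)$. Applying this to $g_r^{-1},\dots,g_1^{-1}$ gives it for $R_c(A)^{-1}$.

Every member of an idempotent ultrafilter contains all ordered finite products of some infinite sequence [HS, Theorem 5.8]. By property 1, applied to the sequence in either order, $G\setminus R$ is not such a member. This gives property 2.

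Suppose that no $2^{r-1}$ left translates of $R$ cover $G$. Given $g_1,\dots,g_n$ with $0\le n<r$, choose $g_{n+1}$ outside every set $h^{-1}R$, where $h$ runs over the $2^n$ increasing products of $g_1,\dots,g_n$, including the empty product. Then $g_1,\dots,g_r$ contradict property 1. The statement for right translates follows by inversion. ∎

### Method

We follow the strategy of Austin [A1]: extend the system until its Furstenberg coupling is governed by σ-algebras of partially invariant sets, then apply an infinitary removal argument of the kind introduced by Tao [Tao]. We also use Ramsey theory to pass to a strongly stationary model, as in [FK2, A2], and we use sated extensions and relative co-induction from [A3].

The obstacle, pointed out in [BRZ], is that couplings defined by IP limits are only asymptotically invariant. They do not directly define extensions of the system.

Our new step is to enlarge the class of systems to the one in Theorem B. In a stationary model, asymptotic invariance becomes exact invariance on the part of the system generated by *later* indices (Lemma 4.1). This gives partially defined automorphisms, which can be completed to transformations satisfying the relations of Theorem B (Proposition 4.2). The resulting extensions need not satisfy the remaining commutation relations, so the generality of Theorem B is needed in our proof of Theorem A.

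Beyond standard measure theory, the proof of Theorem B uses two quoted results: the Milliken–Taylor theorem and Lemma 3.1.

## 2. Homogeneous systems

From now on probability spaces are standard, functions are real-valued, and null sets are ignored. Groups act on functions and random variables by $\gamma f=f\circ\gamma^{-1}$.

An *embedding* of $X$ in $Y$ is the operator $f\mapsto f\circ p$ induced by a measure-preserving map $p:Y\to X$. If a group $G$ acts on both spaces and the embedding is equivariant, we call $Y$ a *$G$-extension* of $X$. We then write $X\subset Y$ and regard functions on $X$ as functions on $Y$.

Fix $d$, and put $V=\{0,\dots,d\}$ and $[r]=\{1,\dots,r\}$.

### 2.1. The acting group

For a countable linearly ordered set $I$, let $\Gamma(I)$ be the group with generators $t_k(n)$, for $1\le k\le d$ and $n\in I$, and relations
$$t_k(n)\,t_l(n')=t_l(n')\,t_k(n)\qquad(k>l,\ n<n').\tag{1}$$
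We call $k$ the *row* and $n$ the *column* of $t_k(n)$. Sending any collection of generators to $1$ respects these relations. Hence $\Gamma(C)$ is naturally a subgroup of $\Gamma(I)$ for $C\subset I$.

The letters $\alpha,\beta$ denote nonempty finite sets of columns. We write $\alpha<\beta$ if every element of $\alpha$ is smaller than every element of $\beta$. Let $t_k(\alpha)$ be the product of the $t_k(n)$, $n\in\alpha$, in increasing order. For $0\le i\le j\le d$ put
$$t_{ij}(\alpha)=t_{i+1}(\alpha)\cdots t_j(\alpha),\qquad t_{ii}(\alpha)=1,$$
and abbreviate $t_{ij}(\{n\})$ to $t_{ij}(n)$. Then
$$t_{ij}(\alpha)\,t_{jk}(\alpha)=t_{ik}(\alpha),\qquad t_{ij}(\alpha)\,t_{ij}(\beta)=t_{ij}(\alpha\cup\beta)\quad(\alpha<\beta).\tag{2}$$
The second identity holds because $t_l(\beta)$ commutes with $t_k(\alpha)$ for $k>l$.

A *block sequence* of length $r$ in $I$ is a sequence $\boldsymbol\alpha=(\alpha_1<\dots<\alpha_r)$. It defines a homomorphism
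$$\phi_{\boldsymbol\alpha}:\Gamma([r])\to\Gamma(I),\qquad t_k(n)\mapsto t_k(\alpha_n).$$
If $\boldsymbol\beta$ is a block sequence in $[r]$, then $\phi_{\boldsymbol\alpha}\phi_{\boldsymbol\beta}=\phi_{\boldsymbol\alpha\circ\boldsymbol\beta}$, where $\boldsymbol\alpha\circ\boldsymbol\beta$ has blocks $\bigcup_{n\in\beta_i}\alpha_n$.

Write $\Gamma=\Gamma(\mathbb Q)$. Let $\Gamma_j\le\Gamma$ be the subgroup generated by rows $1,\dots,j$, so that $\Gamma_0$ is trivial.

### 2.2. Homogeneity

A *marked $\Gamma(I)$-space* is a probability-preserving $\Gamma(I)$-space $X$ with a measurable map $\xi:X\to K$ to a compact metric space. For a block sequence $\boldsymbol\alpha$ of length $r$, let $\nu_{\boldsymbol\alpha}$ be the law of
$$\big(\phi_{\boldsymbol\alpha}(\gamma)\xi\big)_{\gamma\in\Gamma([r])}.$$
This is a measure on $K^{\Gamma([r])}$, invariant under left translation of the index.

A *homogeneous system* is a marked $\Gamma$-space $(X,\mathcal B,\mu,\xi)$ in which the variables $\gamma\xi$ generate $\mathcal B$, and $\nu_{\boldsymbol\alpha}=\nu_r$ depends only on the length $r$ of $\boldsymbol\alpha$. We may identify $X$ with $K^\Gamma$, with $\gamma\xi$ the coordinate at $\gamma$.

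**Lemma 2.1.** *For $N\ge1$, let $X_N$ be a marked $\Gamma(I_N)$-space with $|I_N|\ge N$, all marks taking values in the same $K$. There is a homogeneous system for which each $\nu_r$ is a weak limit of laws $\nu_{\boldsymbol\alpha}$ of the spaces $X_N$, along a sequence with $N\to\infty$.*

*Proof.* We use the finite form of the Milliken–Taylor theorem [Mi, Tay]. It says that, given $M$ and $q$, the following holds for all large $N$. For any $q$-colouring of the block sequences of length at most $M$ in $[N]$, there is a block sequence $\boldsymbol\alpha$ of length $M$ such that the colour of $\boldsymbol\alpha\circ\boldsymbol\beta$ depends only on the length of $\boldsymbol\beta$.

For each $r$, fix a metric on the compact space of probability measures on $K^{\Gamma([r])}$. For $r\le M$, partition this space into finitely many sets of diameter at most $1/M$, and colour each block sequence by the set containing its law. We obtain $N_M\ge M$ and a block sequence $\boldsymbol\alpha^M$ of length $M$ in $I_{N_M}$ such that, for each $r\le M$, the laws $\nu_{\boldsymbol\alpha^M\circ\boldsymbol\beta}$ with $\boldsymbol\beta$ of length $r$ lie within $1/M$ of one another.

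Pass to a subsequence of $M$ along which these laws converge, for each $r$, to a measure $\nu_r$. Each $\nu_r$ is translation-invariant. For every block sequence $\boldsymbol\beta$ of length $r$ in $[s]$, the continuous map $x\mapsto x\circ\phi_{\boldsymbol\beta}$ sends $\nu_s$ to $\nu_r$.

The group $\Gamma$ is the directed union of the groups $\Gamma(C)$ with $C$ finite. Kolmogorov's theorem therefore gives an invariant measure on $K^\Gamma$ whose marginal on $K^{\Gamma(C)}$ is $\nu_{|C|}$. The compatibility with all $\boldsymbol\beta$ shows that this system is homogeneous. ∎

### 2.3. The Furstenberg coupling and satedness

Let $X$ be a homogeneous system, and put $\mathcal L=\sigma(\xi)$. Its *Furstenberg coupling* $\lambda$ is the law on $K^V$ of $(t_{0i}(\alpha)\xi)_{i\in V}$. This does not depend on $\alpha$.

Regard $f\in L^\infty(\mathcal L)$ as a function on $K$, and write $f^{(i)}$ for $f$ evaluated at the $i$th coordinate of $K^V$. We use the same notation for sets and σ-algebras. Writing $\lambda(\cdot)$ also for the integral, we have
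$$\lambda\Big(\prod_{i\in V} f_i^{(i)}\Big)=\int\prod_{i\in V} t_{0i}(\alpha)f_i\,d\mu.$$

For nonempty $e\subset V$, let $\Phi_e$ consist of the sets in $\mathcal L$ fixed by $t_{ij}(n)$ for all $i<j$ in $e$ and all $n\in\mathbb Q$. Thus $\Phi_{\{i\}}=\mathcal L$, and $\Phi_e$ decreases as $e$ grows. By (2),
$$f^{(i)}=f^{(j)}\quad\lambda\text{-a.e.}\qquad\big(f\in L^\infty(\Phi_e),\ i,j\in e\big).\tag{3}$$
For $\emptyset\ne e\subsetneq V$, put
$$\Psi_e=\bigvee_{j\notin e}\Phi_{e\cup\{j\}}\subset\Phi_e.$$

A *homogeneous extension* of $X$ is a homogeneous system $X'$ that is a $\Gamma$-extension of $X$ and satisfies $\mathcal L\subset\mathcal L'$. Primes denote objects attached to $X'$. Note that $\Phi_e\subset\Phi'_e$ and that $\lambda'$ extends $\lambda$.

Call $X$ *sated* if $\mathbb E(f\mid\Psi'_e)=\mathbb E(f\mid\Psi_e)$ for every homogeneous extension $X'$, every $f\in L^2(\mathcal L)$ and every $e$.

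**Lemma 2.2.** *Every homogeneous system has a sated homogeneous extension.*

*Proof.* This is Austin's energy increment argument. We build homogeneous extensions $X=X_1\subset X_2\subset\cdots$. When $X_n$ is constructed, choose a countable dense subset of $L^2(\mathcal L_n)$. Arrange that every pair $(f,e)$, with $f$ in one of these subsets, is treated at infinitely many later stages.

If stage $n$ treats $(f,e)$, choose $X_{n+1}$ so that $\|\mathbb E(f\mid\Psi_e(X_{n+1}))\|_2$ is within $1/n$ of its supremum over all homogeneous extensions of $X_n$.

Let $X_\infty$ be the inverse limit, marked by $(\xi_1,\xi_2,\dots)$. It is homogeneous, because $(\xi_1,\dots,\xi_n)$ is a function of $\xi_n$. Any homogeneous extension $X'$ of $X_\infty$ extends every $X_n$. So every treated pair satisfies
$$\|\mathbb E(f\mid\Psi_e')\|_2\le\|\mathbb E(f\mid\Psi_e(X_\infty))\|_2.$$
Since $\Psi_e(X_\infty)\subset\Psi'_e$, the two conditional expectations are equal. The treated functions are dense in $L^2(\mathcal L_\infty)$, so $X_\infty$ is sated. ∎

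## 3. Completing partial automorphisms

We quote Austin's relative co-induction theorem.

**Lemma 3.1** ([A3, Theorem 2.1]). *Let $H\le G$ be countable groups, let $Y$ be a $G$-space, and let $Y\subset Z$ be an $H$-extension. Then there are a $G$-space $Y'$ and an $H$-equivariant embedding $Z\subset Y'$ such that the composite $Y\subset Y'$ is $G$-equivariant.*

No amenability is assumed here. The space $Y'$ is a relatively independent product over $Y$ of copies of $Z$, one for each coset of $H$.

**Lemma 3.2.** *Let a countable group $G$ act on $Z$. For each $a$ in a countable set, suppose given a subgroup $\Delta_a\le G$, a $\Delta_a$-invariant sub-σ-algebra $\mathcal D_a$, and a measure-preserving automorphism $\tau_a$ of $\mathcal D_a$ commuting with $\Delta_a$. Then $Z$ has a $G$-extension $Z'$ such that every $\tau_a$ extends to an automorphism of $Z'$ commuting with $\Delta_a$.*

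*Proof.* Fix $a$. Regard $\mathcal D_a$ as a $(\Delta_a\times\mathbb Z)$-space, with $\mathbb Z$ acting through $\tau_a$. Then $Z$ is a $\Delta_a$-extension of it. Lemma 3.1 gives a $\Delta_a$-extension $Z\subset Z_1$ such that $\tau_a$ extends to an automorphism of $Z_1$ commuting with $\Delta_a$.

Apply Lemma 3.1 again, to $\Delta_a\le G$ and $Z\subset Z_1$. We obtain $Z\subset Z_1\subset Z_2$, where $Z_2$ is a $G$-extension of $Z$ and a $\Delta_a$-extension of $Z_1$.

Replace $Z$ by $Z_2$, replace $\mathcal D_a$ by the σ-algebra of $Z_1$, and replace $\tau_a$ by its extension. Leave the other pairs $(\mathcal D_b,\tau_b)$ unchanged. The hypotheses still hold, and the domain of $\tau_a$ now contains the whole of the previous space.

Repeat this step, treating each $a$ infinitely often, and let $Z'$ be the inverse limit. For each $a$, the successive domains increase and generate the σ-algebra of $Z'$. The compatible automorphisms on them define an automorphism of $Z'$ commuting with $\Delta_a$. ∎

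## 4. Realizing the Furstenberg coupling in an extension

Throughout this section, fix a homogeneous system $X=K^\Gamma$ and an index $m\in V$.

A *cylinder function* is a bounded Borel function of finitely many of the variables $\gamma\xi$. It is *supported on* $C\subset\mathbb Q$ if these $\gamma$ can be taken in $\Gamma(C)$. For $a\in\mathbb Q$, let $\mathcal B_a$ be the σ-algebra generated by the cylinder functions supported on $(a,\infty)$.

Let $F_0,\dots,F_m$ be cylinder functions supported on a finite set $C=\{c_1<\dots<c_s\}$. Homogeneity, applied to the block sequence $(\alpha,\{c_1\},\dots,\{c_s\})$, shows that
$$\int\prod_{k=0}^mt_{0k}(\alpha)F_k\,d\mu$$
has the same value for all $\alpha<C$. By Kolmogorov's theorem, these values define a probability measure $\Lambda$ on $X^{\{0,\dots,m\}}$ with all marginals equal to $\mu$. On $\mathcal L$-measurable functions it agrees with $\lambda$.

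Again write $F^{(k)}$ for $F$ evaluated at coordinate $k$. Since $t_{0k}(\alpha)=t_{0j}(\alpha)t_{jk}(\alpha)$ and $\mu$ is invariant, the marginal $\Lambda_j$ of $\Lambda$ on coordinates $j,\dots,m$ satisfies
$$\Lambda_j\Big(\prod_{k=j}^mF_k^{(k)}\Big)=\int\prod_{k=j}^mt_{jk}(\alpha)F_k\,d\mu\qquad(\alpha<C).\tag{4}$$

### 4.1. Symmetries of the coupling

Fix $j<m$. The measure $\Lambda_j$ has three kinds of symmetry.

**(S1)** *It is invariant under the diagonal action of $\Gamma_j$.* By (1), an element $\gamma\in\Gamma_j$ commutes with $t_{jk}(\alpha)$ once $\alpha$ lies below all columns occurring in $\gamma$. Invariance then follows from (4).

**(S2)** *It is invariant under the diagonal action of $\operatorname{Aut}(\mathbb Q,<)$.* An order automorphism $\theta$ acts on $\Gamma$ by relabelling columns, and on functions on $X$ by $\gamma\xi\mapsto\theta(\gamma)\xi$. It preserves $\mu$ by homogeneity. Since $\theta(t_{jk}(\alpha)F)=t_{jk}(\theta\alpha)\,\theta F$, it preserves $\Lambda_j$ by (4).

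**(S3)** *For $a\in\mathbb Q$, the formula*
$$U_a\prod_{k=j}^mF_k^{(k)}=\prod_{k=j}^m\big(t_{jk}(a)F_k\big)^{(k)}\qquad\big(F_k\in L^\infty(\mathcal B_a)\big)$$
*defines a linear isometry from the closed span of these products into $L^2(\Lambda_j)$.*

To check this, take cylinder functions $F_k$ supported on a finite set $C\subset(a,\infty)$, and take $\alpha<\{a\}$. By (4) and (2), the integral of the right side is
$$\int\prod_k t_{jk}(\alpha)t_{jk}(a)F_k\,d\mu=\int\prod_kt_{jk}(\alpha\cup\{a\})F_k\,d\mu=\Lambda_j\Big(\prod_kF_k^{(k)}\Big).$$
Thus $U_a$ preserves integrals of products. As it is multiplicative, it preserves their inner products.

Let $\mathcal H\subset L^2(\Lambda_j)$ be the subspace of functions of coordinates $j+1,\dots,m$. Let $\mathcal H_a\subset\mathcal H$ be the closed span of the products $\prod_{k>j}F_k^{(k)}$ with $F_k\in L^\infty(\mathcal B_a)$. For $F\in L^2(\mu)$, let $QF$ be the orthogonal projection of $F^{(j)}$ onto $\mathcal H$.

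**Lemma 4.1.** *The operator $Q$ commutes with $\Gamma_j$. If $F\in L^\infty(\mathcal B_a)$, then $QF\in\mathcal H_a$ and $U_aQF=QF$.*

*Proof.* The symmetries in (S1) and (S2) are unitary and preserve $\mathcal H$, so they commute with $Q$. This proves the first assertion.

For the second, by density we may take $F$ to be a cylinder function supported on a finite set $C\subset(a,\infty)$. Given $\varepsilon>0$, choose a finite sum $W\in\mathcal H$ of products of cylinder functions with $\|QF-W\|_2<\varepsilon$.

The order on $\mathbb Q$ is dense. Hence some order automorphism $\theta$ fixes $C$ pointwise and moves all columns occurring in $W$ into $(a,\infty)$. Then $\theta QF=Q\theta F=QF$ and $\theta W\in\mathcal H_a$. So $QF$ is within $\varepsilon$ of $\mathcal H_a$. As $\varepsilon$ is arbitrary, $QF\in\mathcal H_a$.

Now $U_aF^{(j)}=F^{(j)}$, because $t_{jj}(a)=1$. Also $U_a\mathcal H_a\subset\mathcal H$. By (S3),
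$$\|F^{(j)}-U_aQF\|_2=\|F^{(j)}-QF\|_2.$$
The nearest point of $\mathcal H$ to $F^{(j)}$ is unique, so $U_aQF=QF$. ∎

### 4.2. The extension

**Proposition 4.2.** *There are a $\Gamma$-extension $Y$ of $X$ and embeddings $\pi_0,\dots,\pi_m$ of $X$ in $Y$, with $\pi_m$ the inclusion, such that:*

- **(a)** *$\int_Y\prod_k\pi_kF_k=\Lambda\big(\prod_kF_k^{(k)}\big)$ for all bounded $F_0,\dots,F_m$;*
- **(b)** *$\pi_k$ commutes with $\Gamma_k$;*
- **(c)** *$t_{km}(a)\,\pi_kF=\pi_kF$ for all $a\in\mathbb Q$ and $F\in L^\infty(\mathcal B_a)$.*

*Proof.* We construct $\pi_m,\pi_{m-1},\dots,\pi_0$ in turn, starting with $Y=X$ and $\pi_m$ the identity. Suppose that $j<m$ and that $Y,\pi_{j+1},\dots,\pi_m$ satisfy (a)–(c) for these indices. We use the notation of §4.1 for this $j$.

*Step 1: transfer Lemma 4.1 to $Y$.* By (a), there is an embedding $\Pi:\mathcal H\to L^2(Y)$ given by
$$\Pi\prod_{k>j}F_k^{(k)}=\prod_{k>j}\pi_kF_k.$$
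It commutes with $\Gamma_j$, by (b).

For $k>j$ and $F\in L^\infty(\mathcal B_a)$, we use (2), then (c), then (b) with $t_{jk}(a)\in\Gamma_k$:
$$t_{jm}(a)\,\pi_kF=t_{jk}(a)\,t_{km}(a)\,\pi_kF=t_{jk}(a)\,\pi_kF=\pi_k\big(t_{jk}(a)F\big).$$
Hence $t_{jm}(a)\Pi=\Pi U_a$ on $\mathcal H_a$. By Lemma 4.1, the operator $q=\Pi Q$ commutes with $\Gamma_j$ and satisfies
$$t_{jm}(a)\,qF=qF\qquad\big(F\in L^\infty(\mathcal B_a)\big).\tag{5}$$

*Step 2: adjoin coordinate $j$.* Let $Z=Y\times X$, with the measure determined by
$$\int_Z W\otimes F=\int_YW\cdot qF.$$
This is the relatively independent product of $Y$ and $\Lambda_j$ over $\Lambda_{j+1}$. The diagonal action of $\Gamma_j$ preserves it, because $q$ commutes with $\Gamma_j$.

For $a\in\mathbb Q$, put
$$\mathcal D_a=\mathcal B_Y\otimes\mathcal B_a,\qquad \Delta_a=\langle t_k(n):k\le j,\ n>a\rangle,$$
where $\mathcal B_Y$ is the σ-algebra of $Y$. The group $\Delta_a$ preserves $\mathcal B_a$, and hence $\mathcal D_a$. By (5), the formula
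$$\tau_a(W\otimes F)=\big(t_{jm}(a)W\big)\otimes F$$
defines a measure-preserving automorphism of $\mathcal D_a$. It commutes with $\Delta_a$, since $t_{jm}(a)$ does so by (1).

Lemma 3.2 now gives a $\Gamma_j$-extension $Z'$ of $Z$ on which each $\tau_a$ is globally defined and commutes with $\Delta_a$.

*Step 3: recover an action of $\Gamma$.* Let $\widehat H$ be the group defined like $\Gamma$, but with $j+1$ rows. Map it to $\Gamma$ by fixing the generators in rows $1,\dots,j$ and sending $t_{j+1}(a)$ to $t_{jm}(a)$. This is a homomorphism by (1). It is injective, since killing all rows after $j+1$ gives a left inverse. Denote its image by $H$.

On $Z'$, the action of $\Gamma_j$ and the automorphisms $\tau_a$ satisfy the defining relations of $\widehat H$. Thus $Z'$ is an $H$-space on which $t_{jm}(a)$ acts as $\tau_a$. By construction, $Y\subset Z'$ is $H$-equivariant.

Lemma 3.1 gives $Y\subset Z'\subset Y'$, where $Y'$ is a $\Gamma$-extension of $Y$ and an $H$-extension of $Z'$. The embeddings $\pi_{j+1},\dots,\pi_m$ keep their properties in $Y'$.

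Define $\pi_jF=1\otimes F$. Property (a) for the indices $j,\dots,m$ follows from the definitions of $Z$ and $Q$. Properties (b) and (c) for $\pi_j$ hold in $Z'$ and involve only elements of $H$, so they hold in $Y'$. Replacing $Y$ by $Y'$ completes the induction. ∎

The space $Y$ need not be homogeneous. We now restore homogeneity, keeping the properties we need.

**Proposition 4.3.** *There are a homogeneous extension $X'$ of $X$ and embeddings $\pi_k:L^\infty(\mathcal L)\to L^\infty(\mathcal L')$, for $0\le k<m$, such that:*

- **(a)** *For $F\in L^\infty(\mathcal B)$ and $f_k\in L^\infty(\mathcal L)$,*
$$\int F\prod_{k<m}\pi_kf_k\,d\mu'=\Lambda\Big(F^{(m)}\prod_{k<m}f_k^{(k)}\Big).$$
- **(b)** *If $f\in L^\infty(\Phi_e)$ and $k=\max e<m$, then $\pi_kf\in L^\infty(\Phi'_{e\cup\{m\}})$.*
- **(c)** *For $f_0,\dots,f_m\in L^\infty(\mathcal L)$,*
$$\Big|\lambda\Big(\prod_{k\le m}f_k^{(k)}\Big)\Big|^2\le\|f_m\|_2^2\;\lambda'\Big(\prod_{k<m}(f_k\cdot\pi_kf_k)^{(k)}\Big).$$

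*Proof.* Mark the space $Y$ of Proposition 4.2 by $\eta=(\pi_0\xi,\dots,\pi_m\xi)$, and apply Lemma 2.1 with every $X_N$ equal to $Y$. We obtain a homogeneous system $X'$ with mark $\xi'=(\xi'_0,\dots,\xi'_m)$.

*Proof of (a).* Let $\boldsymbol\beta=(\beta_1<\dots<\beta_r)$ be a block sequence in $\mathbb Q$. By Proposition 4.2(a), the joint law in $Y$ of $\eta$ and $(\phi_{\boldsymbol\beta}(\gamma)\xi)_\gamma$ equals the joint law in $X$ of
$$\big(t_{0k}(\alpha)\xi\big)_{k\le m}\quad\text{and}\quad\big(t_{0m}(\alpha)\phi_{\boldsymbol\beta}(\gamma)\xi\big)_{\gamma\in\Gamma([r])},$$
for any $\alpha<\beta_1$. By homogeneity of $X$, this law depends only on $r$. It is therefore unchanged in the limit.

It follows that $\xi'$ and $(\gamma\xi'_m)_{\gamma\in\Gamma}$ have the same joint law in $X'$ as $\eta$ and $(\gamma\xi)_{\gamma\in\Gamma}$ have in $Y$. Identifying $\gamma\xi$ with $\gamma\xi_m'$ makes $X'$ a homogeneous extension of $X$. The embeddings $f(\xi)\mapsto f(\xi'_k)$, again denoted $\pi_k$, satisfy (a).

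*Proof of (b).* First work in $Y$. By Proposition 4.2(b), the function $\pi_kf$ is fixed by $t_{il}(n)$ for all $i<l$ in $e$. By Proposition 4.2(c), it is fixed by every $t_{km}(n)$, since $\mathcal L\subset\mathcal B_n$. By (2), it is then fixed by $t_{il}(\alpha)$ for all $i<l$ in $e\cup\{m\}$ and all $\alpha$.

Write $\pi_kf=h(\eta)$ with $h$ bounded and Borel. Then $|h(x)-h(y)|^2$ has integral zero under the law of $(\eta,t_{il}(\alpha)\eta)$, for every $\alpha$. All these laws have the same marginals. Approximating $h$ by continuous functions in $L^2$ of that marginal, we see that the integral is also zero under any weak limit of these laws. In particular, $h(\xi')$ is fixed by $t_{il}(n)$ in $X'$.

*Proof of (c).* Put
$$W=\prod_{k<m}\pi_kf_k,\qquad v=\mathbb E(W\mid\mathcal B),\qquad v_n=\prod_{k<m}t_{km}(n)^{-1}f_k\in L^\infty(\mathcal B).$$
Note that $t_{0m}(n)^{-1}t_{0k}(n)=t_{km}(n)^{-1}$. So (a) and the definition of $\Lambda$ give $\langle v,F\rangle=\langle v_n,F\rangle$ for each cylinder function $F$ on $X$ and all sufficiently negative $n$. The $v_n$ are uniformly bounded, so $v_n\to v$ weakly as $n\to-\infty$.

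By (b) and (3), $(\pi_kf_k)^{(k)}=(\pi_kf_k)^{(m)}$ under $\lambda'$. Hence, for every $n$,
$$\lambda'\Big(\prod_{k<m}(f_k\cdot\pi_kf_k)^{(k)}\Big)=\lambda'\Big(W^{(m)}\prod_{k<m}f_k^{(k)}\Big)=\int Wv_n\,d\mu'=\langle v,v_n\rangle.$$
Letting $n\to-\infty$ shows that the left side equals $\|v\|_2^2$. By (a), $\lambda\big(\prod_{k\le m}f_k^{(k)}\big)=\langle v,f_m\rangle$. The Cauchy–Schwarz inequality gives (c). ∎

## 5. Relative independence in sated systems

**Proposition 5.1.** *Let $X$ be homogeneous, let $e,J\subset V$ be disjoint, and let $i\in e$. Suppose that $f\in L^\infty(\Phi_e)$ and $f_j\in L^\infty(\mathcal L)$, for $j\in J$, satisfy*
$$\lambda\Big(f^{(i)}\prod_{j\in J}f_j^{(j)}\Big)\ne0.$$
*Then there are a homogeneous extension $X'$ and functions $u_j\in L^\infty(\Phi'_{e\cup\{j\}})$ such that*
$$\int f\prod_{j\in J}u_j\,d\mu'\ne0.$$

*Proof.* We use induction on $|e|+|J|$, for all homogeneous systems at once. By (3), the hypothesis does not depend on the choice of $i\in e$. The case $J=\emptyset$ is trivial. Otherwise, let $m=\max(e\cup J)$. Every use of Proposition 4.3 below is with this $m$, and with the function $1$ in all unused coordinates.

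*Case 1: $e=\{m\}$.* Take $u_j=\pi_jf_j$, and apply Proposition 4.3(a) and (b).

*Case 2: $m\in e$ and $e_0=e\setminus\{m\}$ is nonempty.* Take $i=\max e_0$. Since $f$ is $\Phi_{e_0}$-measurable, the inductive hypothesis applies to $(e_0,J)$. After replacing $X$ by an extension, we have $w_j\in L^\infty(\Phi_{e_0\cup\{j\}})$ with $\int f\prod_jw_j\,d\mu\ne0$.

Apply Proposition 4.3 to this system. By (a), the embeddings $\pi_0,\dots,\pi_{m-1}$ and the inclusion of $\mathcal L$ have the same joint law as coordinates $0,\dots,m$ under $\lambda$. So (3) gives
$$\pi_if=f,\qquad\pi_iw_j=\pi_{\max(i,j)}w_j.$$
By (b), the function $u_j=\pi_iw_j$ is $\Phi'_{e\cup\{j\}}$-measurable. Moreover,
$$\int f\prod_ju_j\,d\mu'=\int\pi_i\Big(f\prod_jw_j\Big)\,d\mu'=\int f\prod_jw_j\,d\mu\ne0.$$

*Case 3: $m\in J$.* Take $i=\max e$ and $J_0=J\setminus\{m\}$. Proposition 4.3(c) gives an extension in which
$$\lambda'\Big((f\cdot\pi_if)^{(i)}\prod_{j\in J_0}(f_j\cdot\pi_jf_j)^{(j)}\Big)>0.$$
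By (b), the function $u_m=\pi_if$ is $\Phi'_{e\cup\{m\}}$-measurable. In particular, $fu_m$ is $\Phi_e'$-measurable.

Apply the inductive hypothesis to $(e,J_0)$ and the function $fu_m$. In a further extension, it gives functions $u_j$, for $j\in J_0$, with the required measurability and with $\int fu_m\prod_{j\in J_0}u_j\ne0$. ∎

The next statement plays the role of both pleasantness and isotropy in [A1].

**Corollary 5.2.** *Let $X$ be sated, let $i\in e\subsetneq V$, and let $f\in L^\infty(\Phi_e)$. Then*
$$\mathbb E_\lambda\Big(f^{(i)}\ \Big|\ \bigvee_{j\notin e}\mathcal L^{(j)}\Big)=\mathbb E(f\mid\Psi_e)^{(i)}.$$

*Proof.* The right side is measurable with respect to the coordinates outside $e$, because $\Phi_{e\cup\{j\}}^{(i)}=\Phi_{e\cup\{j\}}^{(j)}$ by (3).

The function $h=f-\mathbb E(f\mid\Psi_e)$ is $\Phi_e$-measurable. By satedness, it is orthogonal to $L^2(\Psi'_e)$ in every homogeneous extension. Proposition 5.1 with $J=V\setminus e$ therefore shows that $h^{(i)}$ is orthogonal to every product $\prod_{j\notin e}f_j^{(j)}$. ∎

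## 6. Removal and the proof of Theorem B

The following is a version of the infinitary removal argument of [Tao] and [A1]. We include a full proof.

**Proposition 6.1.** *Let $X$ be sated and let $A_0,\dots,A_d\in\mathcal L$. If $\lambda\big(\bigcap_iA_i^{(i)}\big)=0$, then $\mu\big(\bigcap_iA_i\big)=0$.*

*Proof.* Let $\mathcal I$ be a nonempty family of nonempty subsets of $V$, closed under taking supersets. We prove the assertion for sets
$$A_i\in\bigvee\{\Phi_e:\ i\in e\in\mathcal I\}$$
by induction on $|\mathcal I|$. The family of all nonempty subsets gives the proposition.

If $\mathcal I=\{V\}$, then the two measures in the statement are equal, by (3).

Otherwise choose a minimal member $e$ of $\mathcal I$, so that $e\ne V$. Put
$$\mathcal I'=\mathcal I\setminus\{e\},\qquad\mathcal A_i=\bigvee\{\Phi_{e'}:\ i\in e'\in\mathcal I'\},\qquad\mathcal G=\bigvee_{i\in V}\mathcal A_i^{(i)}.$$
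For $i\notin e$ we have $A_i\in\mathcal A_i$. For $i\in e$ we have $A_i\in\Phi_e\vee\mathcal A_i$ and $\Psi_e\subset\mathcal A_i$.

*Step 1: conditional expectations.* Every member of $\mathcal I'$ contains an index outside $e$. By (3), it follows that $\mathcal G\subset\bigvee_{j\notin e}\mathcal L^{(j)}$. For $i\in e$, Corollary 5.2 therefore gives
$$\mathbb E_\lambda(f^{(i)}\mid\mathcal G)=\mathbb E(f\mid\Psi_e)^{(i)}\qquad\big(f\in L^\infty(\Phi_e)\big).\tag{6}$$
Consequently,
$$\mathbb E_\lambda(h^{(i)}\mid\mathcal G)=\mathbb E(h\mid\mathcal A_i)^{(i)}\qquad\big(h\in L^\infty(\Phi_e\vee\mathcal A_i)\big).\tag{7}$$
Indeed, suppose that $h$ is the product of a $\Phi_e$-measurable function and an $\mathcal A_i$-measurable function. Then (6) shows that the left side of (7) is $\mathcal A_i^{(i)}$-measurable, which gives (7). The general case follows by linearity and density.

*Step 2: approximation with the intersection still null.* Let $\mathcal P$ be a finite $\Phi_e$-measurable partition. Its copy $\mathcal P^*=\mathcal P^{(i)}$ is the same for all $i\in e$. For $i\in e$, put
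$$p_i=\mathbb E(1_{A_i}\mid\mathcal P\vee\mathcal A_i),\qquad B_i=\Big\{p_i>1-\frac1{d+2}\Big\}.$$
For $i\notin e$, put $B_i=A_i$.

Applying (7) to $h=1_P(1_{A_i}-p_i)$ for each $P\in\mathcal P$, we get
$$p_i^{(i)}=\mathbb E_\lambda\big(1_{A_i}^{(i)}\mid\mathcal P^*\vee\mathcal G\big)\qquad(i\in e).$$
The set $D=\bigcap_iB_i^{(i)}$ belongs to $\mathcal P^*\vee\mathcal G$. Hence, for $i\in e$,
$$\lambda\big(D\setminus A_i^{(i)}\big)=\int_D\big(1-p_i^{(i)}\big)\,d\lambda\le\frac{\lambda(D)}{d+2}.$$
For $i\notin e$ we have $D\subset A_i^{(i)}$. Since $\bigcap_iA_i^{(i)}$ is null, it follows that $\lambda(D)\le|e|\,\lambda(D)/(d+2)$. So $\lambda(D)=0$.

*Step 3: the inductive hypothesis.* Fix $P\in\mathcal P$ and $i_0\in e$. For each $i$, choose $B_{i,P}\in\mathcal A_i$ with $B_i\cap P=B_{i,P}\cap P$, taking $B_{i,P}=B_i$ when $i\notin e$. Then
$$P^{(i_0)}\cap\bigcap_iB_{i,P}^{(i)}=P^{(i_0)}\cap D$$
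is $\lambda$-null.

Let $P^+=\{\mathbb E(1_P\mid\Psi_e)>0\}$. This set contains $P$ and belongs to $\mathcal A_{i_0}$. Conditioning on $\mathcal G$ and using (6), we find that
$$(P^+)^{(i_0)}\cap\bigcap_iB_{i,P}^{(i)}$$
is also $\lambda$-null. The inductive hypothesis for $\mathcal I'$, with $P^+\cap B_{i_0,P}$ in position $i_0$, gives $\mu\big(P^+\cap\bigcap_iB_{i,P}\big)=0$. Thus $\mu\big(P\cap\bigcap_iB_i\big)=0$. Summing over $P$ gives $\mu\big(\bigcap_iB_i\big)=0$.

Finally, let $\mathcal P$ run through an increasing sequence of finite partitions generating $\Phi_e$. By martingale convergence, $p_i\to1_{A_i}$ in $L^2$, so $\mu(A_i\triangle B_i)\to0$. Hence $\mu\big(\bigcap_iA_i\big)=0$. ∎

*Proof of Theorem B.* Suppose the theorem fails for some $d$ and $\delta$. Then, for each $N$, there are a $\Gamma([N])$-space $X_N$ and a set $A_N$ of measure at least $\delta$ such that
$$\mu_N\Big(\bigcap_{i=0}^dt_{0i}(\alpha)A_N\Big)<\frac1N\qquad\text{for all nonempty }\alpha\subset[N].$$
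Mark $X_N$ by $1_{A_N}$. Passing to the image measure on $\{0,1\}^{\Gamma([N])}$, we may assume that $X_N$ is standard.

Lemma 2.1 gives a homogeneous system with mark $\xi$ in $\{0,1\}$. Cylinder sets are clopen, so their measures converge under weak limits. Hence the set $A=\{\xi=1\}$ satisfies
$$\mu(A)\ge\delta,\qquad\lambda\Big(\bigcap_{i\in V}A^{(i)}\Big)=0.$$
Both statements persist in the sated extension given by Lemma 2.2. This contradicts Proposition 6.1. ∎

## 7. The colouring analogue is false

In the abelian case, the IP Szemerédi theorem has a colouring counterpart, which follows from the Hales–Jewett theorem. For general groups that counterpart fails, so the invariant measure in Theorem A is essential.

**Proposition 7.1.** *Let $\mathbb F$ be the free group on $g_1,g_2,\dots$. There is a finite colouring of $\mathbb F^3$ with no monochromatic set*
$$\{(x_1,x_2,x_3),\ (gx_1,x_2,x_3),\ (gx_1,gx_2,x_3),\ (gx_1,gx_2,gx_3)\}$$
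*in which $g=g_{n_1}\cdots g_{n_s}$ with $s\ge1$ and $n_1<\dots<n_s$.*

*Proof.* The *sign* of a reduced word is the exponent $\pm1$ of its first letter, or $0$ for the identity. Its *head* is its longest initial segment of letters with that exponent. A *break* is an adjacent pair in the head of the form $g_ag_b$ with $a\ge b$, or $g_a^{-1}g_b^{-1}$ with $a\le b$.

Colour a triple by the signs of its coordinates, the parities of their numbers of breaks, and the set of pairs of coordinates that have the same first letter.

Suppose the displayed set is monochromatic. Then $x_k$ and $gx_k$ have the same sign, which is nonzero because $g\ne1$. Choose $k<l$ such that $x_k$ and $x_l$ have equal signs. The pairs $(x_k,x_l)$, $(gx_k,x_l)$ and $(gx_k,gx_l)$ all occur in the configuration.

If the sign is positive, then $gx_k$ and $gx_l$ both begin with $g_{n_1}$. The colouring forces $x_l$ to begin with $g_{n_1}$ too. Then $gx_l$ has exactly one more break than $x_l$, a contradiction.

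If the sign is negative, then $x_k=g^{-1}(gx_k)$ and $x_l=g^{-1}(gx_l)$ both begin with $g_{n_s}^{-1}$. The colouring forces $gx_k$ to begin with $g_{n_s}^{-1}$ too. Then $x_k$ has exactly one more break than $gx_k$, again a contradiction. ∎
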